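# Summable power-law interactions create no new gapped phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider interacting fermions or spins in any dimension $d$, with few-body interactions whose tails are summable with a positive power of the distance. For two-site terms decaying as $|x-y|^{-\alpha}$, this means $\alpha>d$. Given an infinite-volume ground state with gap $g$, we construct an arbitrarily weak quasi-local flow that maps it to a ground state of an interaction decaying faster than every power. The new interaction also has gap at least $g$ and is arbitrarily close to the original one. We assume no stability of the gap, local topological order, frustration-freeness, or weak coupling. Onsite and translation symmetries can be preserved. The conclusion fails at $\alpha=d=1$.

## 1 Introduction

Gapped phases of lattice systems are usually defined and classified for short-range Hamiltonians. Many physical interactions decay only as a power of the distance. It is therefore a basic question whether such tails can support a gapped phase with no short-range representative.

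Teufel [T1] proved propagation bounds that preserve a polynomial decay exponent and grow polynomially in time. For two-site interactions they apply when $\alpha>2d$, and this threshold is optimal for polynomial growth. These bounds, like those of Teufel–Wessel [TW], control the spectral flow along a path that is already known to be gapped. Here we construct a gapped path from an arbitrary gapped long-range system to a short-range one, for all $\alpha>d$. This range includes dipolar interactions in two dimensions.

We use the interaction norms
$$\|\Psi\|_{p;k}:=\sup_x\sum_{X\ni x}|X|^k(1+\operatorname{diam}X)^p\|\Psi(X)\|,$$
$$\|\Psi\|^{\#}_{a;\kappa}:=\sup_x\sum_{X\ni x}e^{\kappa|X|}(1+\operatorname{diam}X)^a\|\Psi(X)\|$$
of [T1], and call $\Psi$ *almost local* if all the norms $\|\Psi\|_{p;k}$ are finite. Suppose that $\|\Phi\|^\#_{a;\kappa}<\infty$ for some $a,\kappa>0$, and that $\omega$ is a ground state of $\Phi$ with gap $g$. Our main result, Theorem 2.3, gives a flow $\beta$ and an almost local interaction $\Phi'$ such that
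$$\omega\circ\beta\ \text{ is a ground state of }\Phi'\text{ with gap }g .$$
The generator of $\beta$ and the difference $\Phi'-\Phi$ can be made arbitrarily small in any norm $\|\cdot\|_{p;k}$ with $p<a$.

For free fermions with $\alpha>d$, Gong–Guaita–Cirac [GGC] proved that there are no new phases. In that case the tail is small in the one-particle operator norm and can simply be damped. For interacting systems the tail is an extensive perturbation, and truncation can fail. For example, consider the Ising Hamiltonian
$$-\sum_{\langle x,x'\rangle}\sigma_x\sigma_{x'}+\sum_{x,y}J(y-x)\,\sigma_x\sigma_{x+e_1}\sigma_y-\Big(\sum_zJ(z)\Big)\sum_y\sigma_y$$
with $J>0$ and $\sum_z J(z)$ small. The state with all spins down is a gapped ground state. Every truncation of the three-body term leaves an uncompensated field and makes this state metastable.

Gap-stability theorems exclude such behavior by additional hypotheses, such as local topological order [BHM, MZ] or a free reference system [T2]. Lapa–Levin [LL] treat the stability of ground-state degeneracy under weak long-range terms, and Li [Li] bounds the effect of truncation on local expectations. Lepori–Dell'Anna [LD] find new free-fermion phases for slow decay and raise the interacting case. To our knowledge, no earlier result produces a short-range representative for a general interacting gapped state.

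The proof has three steps.

1. We follow the quasi-adiabatic flow [HW, BMNS] while lowering a range cutoff from infinity to a fixed value. The truncated Hamiltonians need not be gapped. Nevertheless, at cutoff $r$ the transported state behaves as a gapped state up to errors $O(r^{-\infty})$. This is a form of the non-equilibrium almost-stationary states of Teufel [T3]; see also Yin–Lucas [YL].
2. We write the part of the transformed Hamiltonian at scale $r$ as an interaction of range $r^{o(1)}$ minus positive terms that almost annihilate the state. This is the main new step. It uses the filtered local terms of Kitaev [Ki, Appendix D] and the filter identity on which the homotopy argument of Kapustin–Sopenko [KS] is based.
3. We correct the positive terms so that they annihilate the state exactly. Adding them to the Hamiltonian cancels its tail and cannot reduce the gap.

Below $\alpha=2d$ we use propagation bounds with stretched-exponential time growth. They concern local Lipschitz seminorms in the sense of De Palma–Marvian–Trevisan–Lloyd [DMTL] and their multi-commutator versions, cf. [BP]. The doubling argument that proves them is modeled on the self-bounding estimates of Chatterjee–Dey [CD] for first-passage percolation.

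### Consequences and limitations

Every long-range gapped state in our class lies in the phase of an almost local one. In particular, any theorem that excludes symmetric gapped ground states for almost local interactions also excludes them for all summable power laws (Corollary 2.5).

We do not claim that $\Phi'$ has finite range, or that it has no other ground states. We also do not address whether a long-range flow can connect two distinct short-range phases.

Section 2 states the results. Sections 3 and 4 contain the dynamical estimates. Sections 5, 6 and 7 carry out the three steps above. Section 8 treats symmetries and the threshold $\alpha=d$.

## 2 Setting and main results

### 2.1 Setting and assumptions

Let $\Gamma$ be a countable metric space with distance $|x-y|$. We assume that its closed balls satisfy $|B_R(x)|\le C_\Gamma(1+R)^d$ for some $d\ge1$, and write $X^{(R)}$ for the $R$-neighborhood of $X$.

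Let $\mathcal A$ be the CAR algebra with a bounded number of modes per site, or a spin algebra with bounded local dimension. In the spin case every observable counts as even. An observable is *homogeneous* if it is even or odd. The tracial conditional expectations $\mathbb F_X:\mathcal A\to\mathcal A_X$ are contractive, parity-preserving $\mathcal A_X$-bimodule maps with $\mathbb F_X\mathbb F_Y=\mathbb F_{X\cap Y}$ [AM].

An interaction assigns an even self-adjoint $\Psi(X)\in\mathcal A_X$ to each nonempty finite set $X$. We often specify one by a list of terms with assigned supports, adding terms that have the same support. Put
$$\|\Psi\|:=\|\Psi\|_{0;0},\qquad \delta_\Psi(A):=i\sum_X[\Psi(X),A].$$
The bracket $i[\Psi,\Psi']$ has the terms $i[\Psi(X),\Psi'(Y)]$ on $X\cup Y$, for $X\cap Y\ne\varnothing$. It generates $[\delta_\Psi,\delta_{\Psi'}]$, and
$$\|i[\Psi,\Psi']\|\le4\|\Psi\|_{0;1}\|\Psi'\|_{0;1}.\tag{2.1}$$
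Let $\mathcal F_a$ be the space of interactions with $\|\Psi\|_{p;k}<\infty$ for all $0\le p<a$ and all $k$.

Paths of interactions are always componentwise norm-continuous. We use two facts from [T1, Theorem 2.9 and Remark 2.10]. First, if $\sup_t\|\Xi_t\|_{p;1}<\infty$ for some $p>0$, the finite-volume dynamics $\tau^{\Xi,\Lambda}$ converge strongly to a cocycle $\tau^\Xi$, and $\partial_t\tau^\Xi_{t',t}=\tau^\Xi_{t',t}\delta_{\Xi_t}$ on local observables. Second, if $\Xi$ has range at most $R$ and $\|\Xi_t\|_{0;1}\le J$, then
$$\|\tau^\Xi_{t',t}(A)-\tau^{\Xi,\Lambda}_{t',t}(A)\|\le|X|\|A\|\,e^{6J|t-t'|-\ell/R},\qquad A\in\mathcal A_X,\quad\Lambda\supseteq X^{(\ell)}.\tag{2.2}$$
For constant paths we write $\tau_t:=\tau_{0,t}$.

**Definition 2.1.** An even state $\omega$ is a *ground state of $\Phi$ with gap $g>0$* if, for every local $A$,
$$-i\,\omega(A^*\delta_\Phi(A))\ge g\big(\omega(A^*A)-|\omega(A)|^2\big).\tag{2.3}$$

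**Hypothesis 2.2.** The interaction is a sum $\Phi=\Phi^{\rm sr}+\Phi^{\rm lr}$, where $\Phi^{\rm sr}$ is almost local and $\|\Phi^{\rm lr}\|^\#_{a;\kappa}<\infty$ for some $a>0$ and $\kappa>0$.

Two-site terms bounded by $C(1+|x-y|)^{-\alpha}$ satisfy this hypothesis for every $0<a<\alpha-d$.

### 2.2 Removal of the tails

**Theorem 2.3 (No new gapped phases).** *Assume Hypothesis 2.2, and let $\omega$ be a ground state of $\Phi$ with gap $g$. Fix $\epsilon>0$, $0\le p<a$, and $k\ge0$. There are an almost local interaction $\Phi'$ and a path $(\Xi_\lambda)_{\lambda\in[0,1]}$, bounded in $\mathcal F_a$, such that:*

*(i) $\omega':=\omega\circ\tau^\Xi_{0,1}$ is a ground state of $\Phi'$ with gap $g$;*

*(ii) $\|\Phi'-\Phi\|_{p;k}\le\epsilon$ and $\sup_\lambda\|\Xi_\lambda\|_{p;k}\le\epsilon$.*

*Proof:* Section 7.

**Corollary 2.4 (Gapped path).** *The derivations $\delta_\Phi$ and $\delta_{\Phi'}$ are joined by a path of generators, continuous on each local observable, along which the transported state satisfies (2.3) with the same $g$.*

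**Corollary 2.5 (Symmetries).** *Suppose that $\Phi^{\rm sr}$, $\Phi^{\rm lr}$, and $\omega$ are invariant under a compact group of parity-preserving onsite automorphisms, under the translations of $\Gamma=\mathbb Z^d$, or under the direct product of the two. Then $\Xi$, $\Phi'$, and $\omega'$ can be chosen invariant.*

*Proofs:* Section 8.

## 3 Propagation bounds for summable interactions

### 3.1 Stretched-exponential time growth

The maps $\Delta_x:=\mathrm{id}-\mathbb F_{\Gamma\setminus\{x\}}$ are commuting idempotents of norm at most two. Put $\Delta_S:=\prod_{x\in S}\Delta_x$ and
$$I_k(B):=\sum_{|S|\le k}\|\Delta_SB\|,\qquad\mathcal B:=\{B\in\mathcal A: I_k(B)<\infty\text{ for all }k\}.$$
Thus $I_0(B)=\|B\|$. Conditional expectations contract each $I_k$, and $\mathbb F_\Lambda B\to B$ in $\mathcal B$ as $\Lambda\nearrow\Gamma$ by dominated convergence. Counting subsets and telescoping give, for $A\in\mathcal A_X$,
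$$I_k(A)\le(3|X|)^k\|A\|,\qquad I_k(B-\mathbb F_{\Gamma\setminus X}B)\le\sum_{x\in X}I_k(\Delta_xB),\tag{3.1}$$
$$I_{k+1}(B)\le\|B\|+\sum_xI_k(\Delta_xB)\le2(k+1)I_{k+1}(B).\tag{3.2}$$

An even $V\in\mathcal A_Z$ commutes with the range of $\mathbb F_{\Gamma\setminus Z}$, and $[V,\cdot]$ commutes with $\Delta_x$ for $x\notin Z$. Hence
$$\|\Delta_S[V,B]\|\le2^{|S\cap Z|+1}\|V\|\sum_{z\in Z}\|\Delta_z\Delta_{S\setminus Z}B\|.\tag{3.3}$$
Summing over $S$, and then over the terms of an interaction, gives
$$I_k([V,B])\le2(3|Z|)^k\|V\|\sum_{z\in Z}I_k(\Delta_zB),\qquad I_k(\delta_\Psi B)\le C_k\|\Psi\|_{0;k}I_{k+1}(B).\tag{3.4}$$

**Lemma 3.1.** *There is $\theta=\theta(a,d)\in(0,1)$ with the following property. Let $\Xi$ be a path bounded in $\mathcal F_a$. For all $k,t',t$ there is a nonnegative kernel $\mu$, with row and column sums at most $e^{C_k(1+|t-t'|)^\theta}$, such that*
$$I_k(\Delta_x\tau B)\le\sum_y\mu(x,y)I_k(\Delta_yB),\tag{3.5}$$
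$$I_k(\tau B)\le e^{C_k(1+|t-t'|)^\theta}I_k(B).\tag{3.6}$$
*Both bounds hold, with the same $\mu$, for $\tau=\tau^\Xi_{t',t}$ and for every $\tau=\tau^{\Xi,\Lambda}_{t',t}$. The constants depend on $\Xi$ only through its norm bounds.*

*Proof.* By Fatou's lemma it suffices to treat finite $\Lambda$. Put $b=a/2$. Let $\|\mu\|_b$ be the supremum of the row and column sums of $(1+|x-y|)^b\mu(x,y)$, and let $\|\mu\|_0$ be the same quantity without the weight.

*Short times.* The observable $B_v=\tau_{v,t}B$ satisfies $\partial_vB_v=-i\sum_{Z\subseteq\Lambda}[\Xi_v(Z),B_v]$. In the equation for $\Delta_SB_v$, the terms with $Z\cap S=\varnothing$ generate an isometric evolution. We bound the other terms by (3.3). For these, the set $(S\setminus Z)\cup\{z\}$ has at most $|S|$ elements.

Let $m_v(x)$ be the sum of $\|\Delta_SB_v\|$ over $S\ni x$ with $|S|\le k+1$. Separating the cases $x\notin Z$ and $x\in Z$ gives
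$$m_{t'}(x)\le m_t(x)+\Big|\int_{t'}^t\sum_z\mathsf k_v(x,z)m_v(z)\,dv\Big|,$$
$$\mathsf k_v(x,z):=C_k\mathbf 1_{x=z}+C_k\sum_{Z\ni x,z}|Z|^{k+1}\|\Xi_v(Z)\|.$$
The norm $\|\cdot\|_b$ is submultiplicative and bounded on the kernels $\mathsf k_v$. Also $m_v(x)\le I_k(\Delta_xB_v)\le2m_v(x)$. Iteration therefore proves (3.5), with $\|\mu\|_b\le C_k$, for $|t-t'|\le1$.

*Long times.* Put $\vartheta=d/(d+b)$ and fix $\theta<1$ with $2^\theta>1+\vartheta$. We use induction on $k$, noting that (3.6) is trivial for $k=0$. Assume (3.6) for $k$. For $|t-t'|\le T$ with $T\ge1$, we then have $I_k(\Delta_x\tau B)\le MI_k(B)$ with $M=e^{CT^\theta}$.

If $\mu$ satisfies (3.5), then so does $\min\{\mu,M\}$. To see this, fix $x$ and let $Y$ be the finite set of $y$ with $\mu(x,y)>M$. Apply the bound with constant $M$, together with (3.1), to $B-\mathbb F_{\Gamma\setminus Y}B$. Apply (3.5) to $\mathbb F_{\Gamma\setminus Y}B$, which is annihilated by $\Delta_y$ for $y\in Y$.

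Suppose now that kernels with $\|\mu\|_b\le N$, where $N\ge1$, exist for all $|t-t'|\le T$. Splitting the sums at distance $N^{1/(d+b)}$ gives
$$\|\min\{\mu,M\}\|_0\le CMN^\vartheta .$$
Composition of evolutions multiplies kernels, and
$$\|\mu\mu'\|_b\le2^b\big(\|\mu\|_b\|\mu'\|_0+\|\mu\|_0\|\mu'\|_b\big).$$
Thus kernels with norm at most $CMN^{1+\vartheta}$ exist for $|t-t'|\le2T$. Since $1+\vartheta<2^\theta$, repeated doubling gives $\log N\le CT^\theta$. This proves (3.5) for $k$. Summing over $x$ and using (3.2) proves (3.6) for $k+1$. ∎

By (3.4), (3.6), and density of the local observables, the evolution equations hold in the Fréchet space $\mathcal B$. All differentiations and Duhamel formulas below are understood on $\mathcal B$.

For a constant path in $\mathcal F_a$, the invariant dense space $\mathcal B$ is a core of the generator, and hence so are the local observables. Consequently, (2.3) implies that the GNS Hamiltonian has a one-dimensional kernel and no other spectrum below $g$.

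### 3.2 Local representatives

For a linear map $T:\mathcal B\to\mathcal A$, put
$$\|T\|_*:=\sup_{B\neq0}\|TB\|/I_1(B),\qquad\operatorname{Ad}\tau\,T:=\tau T\tau^{-1}.$$
Then $\|\delta_\Psi\|_*\le2\|\Psi\|$. The map $\operatorname{Ad}\tau$ increases $\|\cdot\|_*$ by at most the factor in (3.6).

**Lemma 3.2.** *Let $\ell\ge R\ge1$.*

*(i) Let $\Xi$ be as in (2.2). Define $\mathsf L_{t',t}\Psi$ by replacing each term $B$ of $\Psi$, with support $Y$, by $\tau^{\Xi,Y^{(\ell)}}_{t',t}(B)$, with support $Y^{(\ell)}$. Then $\|\mathsf L_{t',t}\Psi\|_{0;k}\le C_k\ell^{(k+1)d}\|\Psi\|_{0;k}$, and*
$$\operatorname{Ad}\tau^\Xi_{t',t}\,\delta_\Psi=\delta_{\mathsf L_{t',t}\Psi}+\delta_\Upsilon,\qquad\|\Upsilon\|_{0;1}\le C\ell^{2d}e^{6J|t-t'|-\ell/R}\|\Psi\|_{0;2}.$$

*(ii) If $\Psi$ has range at most $R$ and $\|\Psi\|<\infty$, then $\delta_\Psi=\delta_{\Psi'}$ for an interaction $\Psi'$ of range at most $2R$ with*
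$$\|\Psi'\|_{p;k}\le C_{p,k}R^{p+(k+1)d}\|\delta_\Psi\|_* .$$

*Proof.* (i) Enlarging all supports by $\ell$ multiplies their cardinalities, and the sum of term norms through a site, by at most $C\ell^d$. The terms of $\Upsilon$ are the differences between the evolutions of $B$ in $Y^{((m+1)\ell)}$ and in $Y^{(m\ell)}$, for $m\ge1$. Bound them by (2.2) and sum over $m$.

(ii) Put $h_x=\sum_{Z\ni x}\Psi(Z)$. Since $h_x$ is even, $\mathbb F_{\Gamma\setminus\{x\}}h_x$ is the average of $U^*h_xU$ over the unitaries of $\mathcal A_{\{x\}}$. Hence $\|\Delta_xh_x\|\le\sup_U\|\delta_\Psi U\|\le3\|\delta_\Psi\|_*$. Enumerate $\Gamma$, and assign the term $\mathbb F_{\{y\ge x\}}\Delta_xh_x$ to $B_R(x)$. The contributions of each $\Psi(Z)$ telescope to $\Psi(Z)$ minus a scalar. ∎

## 4 Expansion of evolved interactions into clusters

From now on $r=2^j$ tends to infinity. Families indexed by $r$ may depend on further parameters. All bounds are then required to be uniform in these parameters, and all interaction terms, including those of the models below, to be continuous in them. In identities between linear maps, $O(r^{-\infty})$ refers to $\|\cdot\|_*$.

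The *$s$-clusters* $Y_1,\dots,Y_q$ of a finite set $Y$ are its connected components when sites at distance at most $s$ are joined. For $B\in\mathcal A_Y$, put
$$\|B\|^\wedge_{Y,s}:=\inf\Big\{\sum_\alpha\prod_i\|A_{\alpha,i}\| \;:\; B=\sum_\alpha A_{\alpha,1}\cdots A_{\alpha,q},\ A_{\alpha,i}\in\mathcal A_{Y_i}\text{ homogeneous}\Big\}.$$
For an interaction, put $\|\Psi\|^\wedge_s:=\sup_x\sum_{Y\ni x}\|\Psi(Y)\|^\wedge_{Y,s}$. The following properties are immediate.

- The norm $\|\cdot\|^\wedge_{Y,s}$ is submultiplicative and does not increase when $Y$ or $s$ is enlarged.
- It is invariant under dynamics in the volume $Y$ with range at most $s$, since these factorize over the clusters.
- Expansion in a product basis gives $\|B\|\le\|B\|^\wedge_{Y,s}\le C^{|Y|}\|B\|$. If $Y$ is a single cluster, then $\|B\|^\wedge_{Y,s}\le2\|B\|$.

**Definition 4.1.** A family of maps $T_r:\mathcal B\to\mathcal A$ is *dilute* if, for every $\varepsilon\in(0,1]$ and every $n$, there is $m$ with the following property. For all large $r$ there is an interaction $\Psi$ with $\|T_r-\delta_\Psi\|_*\le r^{-n}$ such that
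$$|Y|\le r^\varepsilon\ \text{ and }\ \operatorname{diam}Y\le r^{1+\varepsilon}\ \text{ for all supports }Y,\qquad\|\Psi\|\le r^\varepsilon,\qquad\|\Psi\|^\wedge_{r^\varepsilon}\le r^m.\tag{4.1}$$
We call $\Psi$ an *$(\varepsilon,n)$-model* of $T_r$.

A family of finite-range interactions $\Psi_r$ of finite norm is *regular* if $\delta_{\Psi_r}$ is dilute, the range is at most $r^{1+o(1)}$, and $\|\Psi_r\|_{0;k}\le r^{o(1)}$ for every $k$.

The cluster norm in (4.1) is only required to be polynomial, because it will only multiply errors that are $O(r^{-\infty})$.

**Lemma 4.2.** *(i) Finite sums of dilute families are dilute. So are their integrals against weights of total mass $r^{o(1)}$.*

*(ii) For each dilute family $T$ there is a regular family $\widehat T$, with supports of cardinality $r^{o(1)}$, such that $T=\delta_{\widehat T}+O(r^{-\infty})$.*

*(iii) If $\Psi$ and $\Psi'$ are regular, then $[\delta_\Psi,\delta_{\Psi'}]$ is dilute.*

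*Proof.* For (i), add or integrate $(\varepsilon/2,n+1)$-models. For (ii), take a $(1/n,n)$-model and let $n$ increase sufficiently slowly with $r$.

For (iii), the bracket of two $(\varepsilon/5,n')$-models satisfies (4.1), by (2.1) and submultiplicativity. By Lemma 3.2(ii), the difference between a regular interaction and its model can be represented with $\|\cdot\|_{0;1}$-norm at most $Cr^{4d-n'}$. By (2.1), the error in the bracket is at most $r^{-n}$ if $n'$ is large. ∎

Fix exponents $\theta'$ and $\nu$ with $\theta<1/\nu<\theta'<1$.

**Proposition 4.3.** *Let $\Xi_t=\sum_{0\le i\le j}2^{-ia}\Xi_{i,t}$, where $(\Xi_{i,t})$ is a regular family indexed by the scale $2^i$. If $T$ is dilute, then $\operatorname{Ad}\tau^\Xi_{t',t}\,T$ is dilute, uniformly for $|t-t'|\le(\log r)^\nu$.*

*Proof.* We expand in the long terms in the interaction picture, as in [FGCG, T1], but only to finite order. The paths $\Xi$ are uniformly bounded in $\mathcal F_a$. Since $\nu\theta<1$, the factors in Lemma 3.1 are $r^{o(1)}$.

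*Choice of scales.* Given $\varepsilon$ and $n$, put $\rho=r^{\varepsilon/(7d)}$ and $\ell=\rho^3$. Choose $N$, independent of $r$, with $\rho^{-aN}\le r^{-n-2}$. Put $\varepsilon'=\varepsilon/(4(N+1)^2)$.

Let $\Xi^0$ be the part of $\Xi$ with $2^i\le\rho$. For large $r$ its range is at most $\rho^2$. Define $\mathsf L$ using $\Xi^0$ and $\ell$. In the remaining part of $\Xi$, replace each $\Xi_{i,t}$ by an $(\varepsilon',n')$-model, and call the result $V_t$. Then
$$\|V_t\|_{0;N}\le C\rho^{-a}r^{(N+1)\varepsilon'}.$$
By Lemma 3.2(ii), $\Xi-\Xi^0-V$ can be represented with $\|\cdot\|_{0;1}$-norm at most $C\rho^{4d-n'}$.

*The expansion.* Duhamel's formula, Lemma 3.2(i), and (2.1) give, for any interaction $\Upsilon$,
$$\operatorname{Ad}\tau^\Xi_{t',t}\,\delta_\Upsilon=\delta_{\mathsf L_{t',t}\Upsilon}+\int_{t'}^t\operatorname{Ad}\tau^\Xi_{t',v}\,\delta_{i[V_v,\mathsf L_{v,t}\Upsilon]}\,dv+\mathcal E .$$
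Here $\|\mathcal E\|_*\le r^C\rho^{-n'}\|\Upsilon\|_{0;2}$, with $C$ independent of $n'$.

Let $\Psi^0$ be an $(\varepsilon',n')$-model of $T$, and put $v_0=t$ and $\Psi^{q+1}=i[V_{v_{q+1}},\mathsf L_{v_{q+1},v_q}\Psi^q]$. Iterate the formula $N$ times. Our model is the sum over $q<N$ of the time-ordered integrals of $\mathsf L_{t',v_q}\Psi^q$. The remainder is an integral of conjugates of $\delta_{\Psi^N}$.

*Supports.* A term $B_\iota$ of $\Psi^q$, $q\le N$, is labeled by a support $Y$ of $\Psi^0$ and by supports $Z_1,\dots,Z_q$ of $V$. Put $U_\iota=Y\cup Z_1\cup\dots\cup Z_q$. The support of $B_\iota$, also after one more application of $\mathsf L$, lies in $U_\iota^{((N+1)\ell)}$. Its cardinality is at most $Cr^{\varepsilon'}\ell^d\le r^\varepsilon$. Its diameter is at most $Cr^{1+\varepsilon'}$, since each $Z_i$ meets the preceding support. Each operation increases $\|\cdot\|^\wedge_{r^\varepsilon}$ by at most a polynomial factor.

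*Norms.* For a labeled family of terms, put
$$\mathcal N_k:=\sup_y\sum_\iota\big(\mathbf 1_{y\in U_\iota}I_k(B_\iota)+I_k(\Delta_yB_\iota)\big).$$
The kernel in Lemma 3.1 does not depend on the volume, so $\mathsf L$ multiplies $\mathcal N_k$ by at most $r^{o(1)}$. Moreover,
$$\mathcal N_k(i[V,\Upsilon])\le C_k\|V\|_{0;k+1}\,\mathcal N_{k+1}(\Upsilon).$$
To check this, distinguish whether the new support $Z$ contains $y$. If $y\notin Z$, then $\Delta_y$ commutes with $[V(Z),\cdot]$, and we sum (3.4) over $Z$ using (3.2). If $y\in Z$, we use $I_k(\Delta_y\,\cdot)\le2I_k(\cdot)$ and sum (3.4) first over $\iota$ and then over $Z\ni y$.

Since $\mathcal N_N(\Psi^0)\le Cr^{(N+1)\varepsilon'}$, we obtain $\mathcal N_0(\Psi^q)\le r^{\varepsilon/4+o(1)}\rho^{-aq}$ for $q\le N$. Passing from the sets $U_\iota$ to the assigned supports costs a single factor $C\ell^d=Cr^{3\varepsilon/7}$. The time integrals cost $r^{o(1)}$. Hence the model has norm at most $r^\varepsilon$, and the remainder is at most $r^{-n-1}$. Choosing $n'$ large controls all other errors. ∎

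## 5 A flow along the range cutoff

### 5.1 Construction

Let $\Phi_0$ consist of the terms of $\Phi$ with diameter at most one. For $j\ge1$, let $\Phi_j$ consist of those with diameter in $(2^{j-1},2^j]$. Fix a smooth nondecreasing $\chi$ that is zero on $(-\infty,0]$ and one on $[1,\infty)$. Put
$$H_u:=\sum_i\chi(u-i)\Phi_i,\qquad H_\infty:=\Phi,\qquad\tau^u:=\tau^{H_u}.$$
For $u\in[j,j+1]$ we have $\dot H_u=\chi'(u-j)\Phi_j$.

The families $r^a\Phi_j$ and $H_u$, $u\in[j,j+1]$, are regular. To obtain an $(\varepsilon,n)$-model, discard the terms of $\Phi^{\rm lr}$ with more than $(n+1)\kappa^{-1}\log r$ sites, and the terms of $\Phi^{\rm sr}$ with diameter greater than $r^{\varepsilon/(2d)}$. For each remaining term, either $C^{|Y|}$ is polynomial in $r$ or $Y$ is a single cluster.

A *filter* is a real even function $f$ with $|f(t)|\le Ce^{-|t|^{\theta'}}$ such that $\widehat f(\xi)=\int e^{it\xi}f(t)\,dt$ has compact support, takes values in $[0,1]$, and equals one at zero. Gevrey bump functions provide filters with $\widehat f=1$ on any given symmetric interval and with support in any strictly larger one. Put
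$$W_f(t):=\int_{-\infty}^tf(v)\,dv-\mathbf 1_{t>0},\qquad\text{so that}\quad|W_f(t)|\le Ce^{-|t|^{\theta'}/2}.$$

Fix a filter $w$ with $\operatorname{supp}\widehat w\subseteq[-1,1]$. We let its frequency window shrink slowly with the scale:
$$h_j:=1/\log(j+3),\qquad w_j(t):=h_jw(h_jt),\qquad W_j(t):=W_w(h_jt).$$
For every $C$, the integral of $|W_j(t)|e^{C|t|^\theta}$ is $r^{o(1)}$. Its part with $|t|>(\log r)^\nu$ is $O(r^{-\infty})$, because $\nu\theta'>1$.

By Proposition 4.3 and Lemma 4.2(i), the family $r^a\int W_j(t)\operatorname{Ad}\tau^u_t\,\delta_{\Phi_j}\,dt$ is therefore dilute. Take its regular approximation from Lemma 4.2(ii), set to zero for small $j$, and multiply it by $r^{-a}\chi'(u-j)$. This defines a path $(\Sigma_u)_{u\ge0}$ such that $r^a\Sigma_u$ is regular and
$$\delta_{\Sigma_u}=\int W_j(t)\operatorname{Ad}\tau_t^u\,\delta_{\dot H_u}\,dt+O(r^{-\infty}),\qquad u\in[j,j+1].\tag{5.1}$$
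In particular, $\|\Sigma_u\|_{p;k}\le r^{p-a+o(1)}$.

Let $\gamma_{u,v}$ be the cocycle generated by $\Sigma$, and fix a large integer $j_0$. The path
$$\Xi_\lambda:=-j_0\lambda^{-2}\,\Sigma_{j_0/\lambda},\qquad\Xi_0:=0,\tag{5.2}$$
is bounded in $\mathcal F_a$ on $[0,1]$. It extends $\gamma$ to $u,v\in[j_0,\infty]$, with $\gamma_{\infty,j_0}=\tau^\Xi_{0,1}$. By Lemma 3.1, these maps are uniformly bounded in each norm $I_k$. Define
$$\omega':=\omega\circ\gamma_{\infty,j_0},\qquad K_u:=\operatorname{Ad}\gamma_{j_0,u}\,\delta_{H_u},\qquad\sigma^u_t:=\gamma_{j_0,u}\tau_t^u\gamma_{u,j_0}.$$
Then $\omega'$ satisfies (2.3) for the generator $K_\infty$ of $\sigma^\infty$. Also,
$$K_{j+1}-K_j=\int_j^{j+1}\operatorname{Ad}\gamma_{j_0,u}\big(\delta_{\dot H_u}+[\delta_{\Sigma_u},\delta_{H_u}]\big)\,du.$$
Proposition 4.3 applies to $\gamma_{j_0,u}$, since $u\le j+1\le(\log r)^\nu$ for large $j$. Together with Lemma 4.2, it shows that
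$$K_j\ \text{ and }\ r^a(K_{j+1}-K_j)\ \text{ are dilute, uniformly in }j_0\le j.\tag{5.3}$$

### 5.2 The gap persists to all orders

We now fix $j_0$ and work in the GNS representation of $\omega'$, with cyclic vector $\Omega$. Put $\pi^\perp=1-|\Omega\rangle\langle\Omega|$ and $\sigma_f^u=\int f(t)\sigma^u_t\,dt$. For the rest of the paper, $f$ is a fixed filter with $\operatorname{supp}\widehat f\subseteq[-g/2,g/2]$.

**Lemma 5.1.** *For every $n$ and all sufficiently large $u$,*
$$\|\pi^\perp\sigma^u_f(B)\Omega\|\le C_n2^{-nau/2}I_n(B),\qquad B\in\mathcal B.$$

*Proof.* For $u\in[j,j+1]$,
$$\partial_u\sigma_t^u=\gamma_{j_0,u}\Big(\delta_{\Sigma_u}\tau^u_t-\tau_t^u\delta_{\Sigma_u}+\int_0^t\tau^u_v\delta_{\dot H_u}\tau^u_{t-v}\,dv\Big)\gamma_{u,j_0}.$$
Insert (5.1), and use the identity
$$W_j(v)-W_j(v-t)+\mathbf 1_{v>0}-\mathbf 1_{v>t}=\int_{v-t}^vw_j.\tag{5.4}$$
For any fixed filter $\varphi$, this gives $\partial_u\sigma^u_\varphi=L^u_\varphi+O(r^{-\infty})$, where
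$$L_\varphi^u:=\iint\varphi(v+v')\Big(\int_{-v'}^vw_j\Big)\,\sigma^u_v\,\big(\operatorname{Ad}\gamma_{j_0,u}\,\delta_{\dot H_u}\big)\,\sigma^u_{v'}\,dv\,dv'.$$

We need two properties of this map. First, (5.4), (3.4), and (3.6) give
$$I_k(L^u_\varphi B)\le r^{-a+o(1)}I_{k+1}(B).$$
Second, for fixed $v'$, the scalar factor in the integrand has Fourier transform in $v$ supported in $\operatorname{supp}\widehat\varphi+[-h_j,h_j]$. Hence $\sigma^u_{\varphi'}L^u_\varphi=L^u_\varphi$ whenever $\varphi'$ is a filter whose Fourier transform equals one on this set.

Choose filters $f_0=f,f_1,\dots,f_n$ with Fourier support in $(-g,g)$, such that $\widehat f_{m+1}=1$ on a neighborhood of $\operatorname{supp}\widehat f_m$. Since $h_j\to0$, we have $L^u_{f_m}=\sigma^u_{f_{m+1}}L^u_{f_m}$ for all large $u$.

As $u\to\infty$, $\sigma^u_{f_m}(B)$ converges to $\sigma^\infty_{f_m}(B)$, and the gap gives $\pi^\perp\sigma^\infty_{f_m}(B)\Omega=0$. Therefore, for $m<n$,
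$$\|\pi^\perp\sigma^u_{f_m}(B)\Omega\|\le\int_u^\infty\|\pi^\perp\sigma^{u'}_{f_{m+1}}(L^{u'}_{f_m}B)\Omega\|\,du'+O(r^{-\infty})I_1(B).$$
We start from the trivial bound at $m=n$. Downward induction bounds the left side by $C2^{-(n-m)au/2}I_{n-m}(B)$. ∎

We will also use the following consequence of (3.1), valid for any interaction $\Upsilon$:
$$|\omega'(\delta_\Upsilon B)|\le2I_1(B)\sup_x\sum_{Y\ni x}\|\Upsilon(Y)\Omega\|.\tag{5.5}$$

**Proposition 5.2.** *(i) We have $|\omega'(K_jB)|\le O(r^{-\infty})I_1(B)$.*

*(ii) There is $C_0=C_0(a)$ such that, for every large $s$, there is an interaction $G$ with one term $G_x$ on each ball $B_{s^{C_0}}(x)$, satisfying*
$$\|G_x\|\le s^{C_0},\qquad\|G_x\Omega\|=O(s^{-\infty}),$$
$$\Big\|\int f(t)\tau_t^G(A)\Omega\,dt-\omega'(A)\Omega\Big\|\le O(s^{-\infty})\|A\|\qquad\text{for }A\in\mathcal A_X,\ |X|\le s .$$

*Proof.* Let $A\in\mathcal A_X$ with $|X|\le r^{a/4}$. Lemma 5.1 and (3.1) give
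$$\|\pi^\perp\sigma^j_f(A)\Omega\|\le O(r^{-\infty})\|A\|.$$
Suppose that $G$ is a finite-range interaction of finite norm with $\delta_G=K_j+O(r^{-\infty})$. Then
$$\tau^G_t(A)-\sigma^j_t(A)=\int_0^t\tau^G_v(\delta_G-K_j)\sigma^j_{t-v}(A)\,dv.$$
By (3.6), the two filtered evolutions of $A$ differ by $O(r^{-\infty})\|A\|$.

Apply this first to the regular approximation $\widehat K_j$ of $K_j$, whose supports have $r^{o(1)}$ sites. Define $\mathsf L_t$ using the dynamics of $\widehat K_j$ and $\ell=r^5$, and put
$$G:=\int_{-r}^rf(t)\,\mathsf L_t\widehat K_j\,dt.$$
This dynamics commutes with its generator, so Lemma 3.2(i) gives $\delta_G=K_j+O(r^{-\infty})$.

Subtract from each term of $G$ its expectation. By the preceding estimates and (2.2), the term arising from $\widehat K_j(Z)$ then annihilates $\Omega$ up to $O(r^{-\infty})\|\widehat K_j(Z)\|$. Assign this term to one site $x\in Z$, and let $G_x$ be the sum of the terms assigned to $x$. Then $G_x\in\mathcal A_{B_{r^6}(x)}$, $\|G_x\|\le r$, and $\|G_x\Omega\|=O(r^{-\infty})$.

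Now (5.5) proves (i). By (i) and (3.6), $\omega'(\sigma^j_f(A))=\omega'(A)+O(r^{-\infty})\|A\|$. This identifies the component of $\sigma^j_f(A)\Omega$ along $\Omega$. To obtain (ii), let $r$ be the smallest power of two with $r\ge\max\{s,s^{4/a}\}$. ∎

## 6 Domination by short-range interactions

For large $s$, let $G$ be the interaction of Proposition 5.2(ii), and write $\tau=\tau^G$. Choose $\ell=\ell(s)=s^{C_1}$, with $C_1=C_1(a,d)$ so large that the exponential in (2.2) is at most $e^{-s}$ for $|t|\le s$. Let $G_\Lambda$ be the sum of the terms of $G$ supported in $\Lambda$. Then
$$\|e^{itG_\Lambda}\Omega-\Omega\|\le|\Lambda|\,O(s^{-\infty})\qquad(|t|\le s),\tag{6.1}$$
$$\Big\|\int_{-s}^sf(t)\tau_t^{G,X^{(\ell)}}(A)\Omega\,dt-\omega'(A)\Omega\Big\|\le O(s^{-\infty})\|A\|\qquad(A\in\mathcal A_X,\ |X|\le s).\tag{6.2}$$

### 6.1 A single term

**Lemma 6.1.** *Let $|X|\le s$. Let $A_\alpha\in\mathcal A_X$ be finitely many homogeneous contractions, and let $(p_\alpha)$ be a probability vector. There is an even contraction $Q\in\mathcal A_{X^{(\ell)}}$ such that, for every unit vector $\phi$,*
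$$\|(1-Q)\Omega\|=O(s^{-\infty}),\qquad\sum_\alpha p_\alpha\big\|Q^*\big(A_\alpha-\omega'(A_\alpha)\big)Q\phi\big\|=O(s^{-\infty}).$$
*The bounds are uniform in $X$, $(A_\alpha)$, $(p_\alpha)$, and $\phi$.*

*Proof.* Put $\Lambda=X^{(\ell)}$ and $\Pi=\widehat f(G_\Lambda)$, so that $0\le\Pi\le1$. For $A\in\mathcal A_X$, (6.1) and (6.2) give
$$\Pi A\Omega=\int f(t)\tau^{G,\Lambda}_t(A)e^{itG_\Lambda}\Omega\,dt=\omega'(A)\Omega+O(s^{-\infty})\|A\|.$$
Set $N_\alpha=\Pi(A_\alpha-\omega'(A_\alpha))\Pi$. These operators are homogeneous, since $\omega'$ is even. Hence $M=\sum_\alpha p_\alpha N_\alpha^*N_\alpha$ is even, and $\omega'(M)\le\zeta^2$ for some positive $\zeta=O(s^{-\infty})$.

Let $E$ be the spectral projection of $M$ for $[0,\zeta]$, and put $Q=\Pi E$. Then $\|(1-E)\Omega\|^2\le\zeta$, which gives the first bound. By Cauchy–Schwarz, the sum in the second bound is at most $\|EME\|^{1/2}\le\zeta^{1/2}$. ∎

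**Lemma 6.2.** *Let $|Y|\le s$, and let $D\in\mathcal A_Y$ be even and self-adjoint. Up to a scalar,*
$$D=\sum_{i=1}^q\mathcal C_i-P,\qquad q\le s,$$
*where $\mathcal C_i$ and $P$ are even, nonnegative, supported in $Y^{(\ell)}$, and of norm at most $8s^2\|D\|$. Each $\mathcal C_i$ has a support of diameter at most $4s\ell$, and*
$$\omega'(P)\le4\|D\Omega\|+O(s^{-\infty})\|D\|^\wedge_{Y,s}.$$

*Proof.* Normalize $\|D\|^\wedge_{Y,s}=1$. Let $Y_1,\dots,Y_q$ be the $2\ell$-clusters of $Y$. Their $\ell$-neighborhoods are disjoint and have diameter at most $4s\ell$. Write
$$D^2=z\sum_\alpha p_\alpha A_{\alpha,1}\cdots A_{\alpha,q},$$
with $0\le z\le2$, a probability vector $(p_\alpha)$, and homogeneous contractions $A_{\alpha,i}\in\mathcal A_{Y_i}$. For each $i$, take $Q_i$ from Lemma 6.1 for the family $(A_{\alpha,i})_\alpha$. Put $Q=Q_1\cdots Q_q$.

In $Q^*D^2Q$, replace the factors $Q_i^*A_{\alpha,i}Q_i$ by $\omega'(A_{\alpha,i})Q_i^*Q_i$, one at a time. Factors with different $i$ commute or anticommute, so each difference can be moved to the right. Lemma 6.1 gives
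$$\|Q^*D^2Q-cQ^*Q\|=O(s^{-\infty})$$
for a scalar $c$ with $|c|\le2$. Since $Q\Omega=\Omega+O(s^{-\infty})$, evaluation in $\Omega$ shows that $c=\|D\Omega\|^2+O(s^{-\infty})$. Thus
$$\|DQ\|\le\|D\Omega\|+O(s^{-\infty}).$$

Next, $\|D-(1-Q)^*D(1-Q)\|\le3\|DQ\|$ and $1-Q=\sum_iQ_1\cdots Q_{i-1}(1-Q_i)$. Therefore
$$D\le\sum_i\mathcal C_i+3\|DQ\|,\qquad\mathcal C_i:=q\|D\|\,(1-Q_i)^*(1-Q_i).$$
Let $P$ be the difference of the two sides. The bound on $\omega'(P)$ follows from $\omega'(\mathcal C_i)=O(s^{-\infty})$. ∎

### 6.2 Interactions that almost preserve the state

An interaction may almost preserve $\omega'$ even though none of its terms almost annihilates $\Omega$. Lemma 6.2 alone is then insufficient. We handle the cancellations between terms by a filter identity and by completing a square.

Say that a family of interactions $\Psi$ has *type $(\varepsilon,n)$* if, for large $r$, it satisfies (4.1) for some $m$ and
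$$|\omega'(\delta_\Psi B)|\le r^{-n}I_1(B).$$
For an interaction $\mathcal P$ with nonnegative terms, put $\langle\mathcal P\rangle:=\sup_x\sum_{Y\ni x}\omega'(\mathcal P(Y))$.

**Lemma 6.3.** *There is $C_2=C_2(a,d)\ge2$ with the following property. Let $\Psi$ have type $(\varepsilon,n)$, where $C_2\varepsilon\le1/2$, and let $r^{-1}\le\eta\le1$. Then, for large $r$,*
$$\delta_\Psi=\delta_{\mathcal C}-\delta_{\mathcal P}+\eta\,\delta_{\Psi'}+O(r^{-\infty}),$$
*where*

- *$\mathcal C$ has range at most $r^{C_2\varepsilon}$, and $\|\mathcal C\|\le\eta^{-1}r^{C_2\varepsilon}$;*
- *$\mathcal P$ has nonnegative terms and range at most $r^2$, with $\|\mathcal P\|\le r^{C_2}$ and $\langle\mathcal P\rangle\le r^{C_2-n}$;*
- *$\Psi'$ has type $(C_2\varepsilon,\,n/2-C_2)$.*

*Proof.* Take $s=r^\varepsilon$, so that errors $O(s^{-\infty})$ are $O(r^{-\infty})$. Define $\mathsf L_t$ using $G$ and $\ell(s)$. Exponents denoted by $C$ depend only on $a$ and $d$, and $C_2$ is chosen larger than all of them.

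The distributional derivative of $W_f$ is $f$ minus the Dirac mass at zero. Integration by parts therefore gives
$$\delta_\Psi=\int_{-s}^sf(t)\operatorname{Ad}\tau_t\,\delta_\Psi\,dt+\int_{-s}^sW_f(t)\operatorname{Ad}\tau_t\,\delta_{i[G,\Psi]}\,dt+O(r^{-\infty}).\tag{6.3}$$
The boundary terms are negligible by the decay of $W_f$ and Lemma 3.2(i).

*The first integral.* Up to $O(r^{-\infty})$, it is generated by the terms
$$D_Y=\int_{-s}^sf(t)\,\tau_t^{G,Y^{(\ell)}}\big(\Psi(Y)-\omega'(\Psi(Y))\big)\,dt.$$
By (6.2), $\|D_Y\Omega\|\le O(r^{-\infty})\|\Psi(Y)\|$. Choose $s'=s^C$ larger than the range of $G$ and than every $|Y^{(\ell)}|$. Then
$$\|D_Y\|^\wedge_{Y^{(\ell)},s'}\le2\|f\|_{L^1}\|\Psi(Y)\|^\wedge_{Y,s}.$$
Apply Lemma 6.2, with $s'$ in place of $s$, to each $D_Y$. The operators $\mathcal C_i$ form an interaction with range and norm at most $s^C$. The operators $P$ form a nonnegative interaction with range at most $r^2$ and norm at most $s^C$. Its expectation $\langle\cdot\rangle$ is $O(r^{-\infty})$, because $\|\Psi\|^\wedge_s$ is polynomial in $r$. We include these interactions in $\mathcal C$ and $\mathcal P$, respectively.

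*The second integral.* Write $G_x=c_{x,+}^2-c_{x,-}^2$, using the square roots of the positive and negative parts of $G_x$. For $c=c_{x,\pm}$, put
$$F=F_{x,\pm}:=-\delta_\Psi(c)=i\sum_Y[c,\Psi(Y)].$$
This operator is even, self-adjoint, supported in $B_{2r^{1+\varepsilon}}(x)$, and of norm at most $s^C$. The derivation $\delta_{i[G,\Psi]}$ is generated by the terms $\pm(cF+Fc)$.

We have $\|c\Omega\|^2\le\|G_x\Omega\|=O(r^{-\infty})$. By the Leibniz rule and the type of $\Psi$,
$$\|F\Omega\|^2=-\omega'\big(\delta_\Psi(Fc)\big)+\omega'\big(\delta_\Psi(F)\,c\big)\le r^{C-n}.\tag{6.4}$$

For either sign $\varsigma$,
$$\varsigma(cF+Fc)=\eta^{-1}c^2+\eta F^2-\big(\eta^{-1/2}c-\varsigma\eta^{1/2}F\big)^2.$$
Use this identity with $\varsigma=\pm\operatorname{sgn}W_f(t)$. Its three summands define three interactions. Up to $O(r^{-\infty})$, the second integral in (6.3) is obtained by applying $\int_{-s}^s|W_f(t)|\,\mathsf L_t(\cdot)\,dt$ to each of them.

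- The terms $\eta^{-1}c^2$ give an interaction of range at most $s^C$ and norm at most $\eta^{-1}s^C$. We include it in $\mathcal C$.
- We treat each subtracted square as one term on $B_{2r^{1+\varepsilon}}(x)$. The map $\mathsf L_t$ preserves its positivity. By (6.1), it changes its expectation by $O(r^{-\infty})$. By (6.4), the resulting interaction can be included in $\mathcal P$.
- We expand $F^2$ as a sum over pairs $Y,Y'$, with supports $B_{s^{C_0}}(x)\cup Y\cup Y'$, and call the resulting evolved and integrated interaction $\Psi'$.

Both $Y$ and $Y'$ meet the ball $B_{s^{C_0}}(x)$. Hence the norm and the support cardinalities of $\Psi'$ are at most $s^C$, and its range is at most $5r^{1+\varepsilon}$. Its cluster norm at distance $r^{C_2\varepsilon}$ is polynomial, by submultiplicativity.

It remains to show that $\Psi'$ almost preserves $\omega'$. By Lemma 3.2(i), treating each $F^2$ as one term on $B_{2r^{1+\varepsilon}}(x)$ changes $\delta_{\Psi'}$ only by $O(r^{-\infty})$. By (6.1) and (6.4), the resulting terms annihilate $\Omega$ up to $r^{C-n/2}$. Now apply (5.5). ∎

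**Proposition 6.4.** *Let $T$ be dilute, with $|\omega'(TB)|\le O(r^{-\infty})I_1(B)$. Then, for large $r$,*
$$T=\delta_{\mathcal C}-\delta_{\mathcal P}+O(r^{-\infty}).$$
*The range and the norm of $\mathcal C$ are at most $r^{o(1)}$. The interaction $\mathcal P$ has nonnegative terms and range at most $r^2$, with $\|\mathcal P\|\le r^{C_2+1}$ and $\langle\mathcal P\rangle=O(r^{-\infty})$.*

*Proof.* Fix $0<\varepsilon_0\le1/2$ and $n$. Put $\eta=r^{-\varepsilon_0}$, and choose $N$ with $N\varepsilon_0\ge n+2$. An $(\varepsilon_0C_2^{-N},n'+1)$-model of $T$ has type $(\varepsilon_0C_2^{-N},n')$. Choose $n'$ so large that it still exceeds $n+C_2+1$ after $N$ applications of $n'\mapsto n'/2-C_2$.

Apply Lemma 6.3 to this model, and then successively to the remainders, $N$ times in total. The last remainder has $\|\cdot\|_*$-norm at most $2r\eta^N$. For large $r$ we obtain a decomposition in which the error and $\langle\mathcal P\rangle$ are at most $r^{-n}$. The interaction $\mathcal C$ has range at most $r^{\varepsilon_0}$ and norm at most $r^{3\varepsilon_0}$, and $\|\mathcal P\|\le r^{C_2+1}$.

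Finally, let $\varepsilon_0\to0$ and $n\to\infty$ sufficiently slowly with $r$. ∎

## 7 Proof of the main theorem

We first make the positive terms annihilate $\Omega$ exactly.

**Lemma 7.1.** *Let $\mathcal P$ have the properties stated in Proposition 6.4. For large $r$ there is an interaction $\mathcal U$, with $\|\mathcal U\|_{p;k}=O(r^{-\infty})$ for all $p$ and $k$, such that*
$$-i\,\omega'\big(A^*\delta_{\mathcal P+\mathcal U}(A)\big)\ge0\qquad\text{for every local }A.$$

*Proof.* Assign each term of $\mathcal P$ to one site of its support. This groups the terms into operators $P_x\ge0$ on $B_{r^2}(x)$. Fix $x$, and put $b_0=P_x^{1/2}$, $R_0=r^2$, and $R_{m+1}=R_m^{C_3}$.

Suppose that $b_m\in\mathcal A_{B_{R_m}(x)}$ is even. Apply Lemma 6.1, with $s=C_\Gamma(1+R_m)^d$, to the single operator $b_m^*b_m$, normalized if it is nonzero. Call the resulting contraction $Q_m$, and put
$$b_{m+1}:=b_m(1-Q_m).$$
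For a sufficiently large fixed $C_3$, this operator is supported in $B_{R_{m+1}}(x)$.

We have $\|b_m\|\le2^m\|b_0\|\le R_m^C$. Hence, uniformly in $x$, $m$, and $r$,
$$\|b_m\Omega\|=O(R_m^{-\infty}),\qquad\|b_mQ_m\|^2\le\|b_m\Omega\|^2+O(R_m^{-\infty})=O(R_{m+1}^{-\infty}).$$
The first bound holds by assumption for $m=0$, and by the bound on $(1-Q_{m-1})\Omega$ for $m\ge1$. Thus $b_m$ converges in norm to an operator $b$ with $b\Omega=0$.

Let $\mathcal U$ have the terms $b_{m+1}^*b_{m+1}-b_m^*b_m$ on $B_{R_{m+1}}(x)$, for all $x$ and $m$. These terms are $O(R_{m+1}^{-\infty})$, which gives the norm bounds. The terms of $\mathcal P+\mathcal U$ belonging to $x$ sum to $b^*b$, and
$$\omega'(A^*[b^*b,A])=\|bA\Omega\|^2\ge0.$$
Summing over $x$ completes the proof. ∎

**Proof of Theorem 2.3.** We use the path $\Xi$ of (5.2) and the state $\omega'$ of Section 5.

*An interaction for the transformed generator.* Put $\widehat K_{j_0}=H_{j_0}$. For $j>j_0$, let $\widehat K_j$ be the regular approximation of $K_j$. By (5.3) and Lemma 4.2(ii), the difference $\delta_{\widehat K_{j+1}}-\delta_{\widehat K_j}$ is generated, up to $O(r^{-\infty})$, by $r^{-a}$ times a regular interaction. The error comes from an interaction of range at most $r^2$, so Lemma 3.2(ii) applies to it. We obtain interactions $\Psi_j$, of range at most $2r^2$, with
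$$\delta_{\Psi_j}=\delta_{\widehat K_{j+1}}-\delta_{\widehat K_j},\qquad\|\Psi_j\|_{p';k'}\le r^{p'-a+o(1)}$$
for all $p'$ and $k'$. These bounds are uniform in $j_0$. Hence
$$\Phi^\infty:=H_{j_0}+\sum_{j\ge j_0}\Psi_j\in\mathcal F_a.$$
On local observables, $\delta_{\Phi^\infty}=\lim_jK_j=K_\infty$. Thus $\omega'$ is a ground state of $\Phi^\infty$ with gap $g$.

Choose $j_0$ so large that
$$\sup_\lambda\|\Xi_\lambda\|_{p;k}\le\epsilon,\qquad\|\Phi-H_{j_0}\|_{p;k}+\sum_{j\ge j_0}\|\Psi_j\|_{p;k}\le\epsilon/2.$$

*Cancellation of the tail.* By (5.3) and Proposition 5.2(i), Proposition 6.4 applies to $T=r^a(K_{j+1}-K_j)$. Multiply the resulting decomposition by $r^{-a}$, and represent its error by Lemma 3.2(ii). For all large $j$ this gives the exact identity
$$\delta_{\Psi_j}=\delta_{\mathcal C_j}-\delta_{\mathcal P_j}+\delta_{\mathcal E_j}.$$
Let $\mathcal U_j$ be the correction of $\mathcal P_j$ from Lemma 7.1. For all $p'$ and $k'$, now including $p'\ge a$,
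$$\|\mathcal C_j\|_{p';k'}\le r^{-a+o(1)},\qquad\|\mathcal E_j\|_{p';k'}+\|\mathcal U_j\|_{p';k'}=O(r^{-\infty}).$$
The first bound holds because $\mathcal C_j$ has range $r^{o(1)}$. Both bounds are summable over $r=2^j$. For large $j_1$, define
$$\Phi':=H_{j_0}+\sum_{j_0\le j<j_1}\Psi_j+\sum_{j\ge j_1}(\mathcal C_j+\mathcal E_j+\mathcal U_j).$$
The first two parts have finite range, so $\Phi'$ is almost local. Choose $j_1$ so large that the last sum has $\|\cdot\|_{p;k}$-norm at most $\epsilon/2$. This proves (ii).

*The gap.* On local observables,
$$\delta_{\Phi'}=\delta_{\Phi^\infty}+\sum_{j\ge j_1}\delta_{\mathcal P_j+\mathcal U_j}.$$
The first summand satisfies (2.3) in the state $\omega'$. By Lemma 7.1, every other summand makes a nonnegative contribution to the left side of (2.3). This proves (i). ∎

## 8 Gapped paths, symmetries, and the decay threshold

**Proof of Corollary 2.4.** First follow the generators $\operatorname{Ad}\tau^\Xi_{\lambda,0}\,\delta_\Phi$, with the states $\omega\circ\tau^\Xi_{0,\lambda}$. Conjugation preserves the gap, and this path ends at $\delta_{\Phi^\infty}$. Then follow the straight segment from $\Phi^\infty$ to $\Phi'$ in $\mathcal F_a$, keeping the state $\omega'$ fixed. Inequality (2.3) is preserved by convex combinations of interactions. ∎

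**Proof of Corollary 2.5.** The models that define $\Sigma_u$ are built from $\Phi^{\rm sr}$ and $\Phi^{\rm lr}$ by truncation, brackets, evolution in neighborhoods, and integration. These operations commute with the symmetries. The enumeration in Lemma 3.2(ii) enters only the error estimates for these models. Hence $\Xi$ and $\omega'$ are invariant.

Every image of $\Phi'$ under a symmetry therefore satisfies the conclusions of Theorem 2.3, with the same norms. Average these images over the compact group, and over translations in growing boxes. Then pass to a componentwise convergent subsequence. The limit is invariant and obeys the same norm bounds. Uniform decay of the tails lets (2.3) pass to the limit. ∎

**Remark 8.1 (Failure at $\alpha=d=1$).** Let $\omega$ be the half-filled Fermi sea on $\mathbb Z$, with Fermi projection $P_F$. It is the gapped ground state of the one-particle Hamiltonian $1-2P_F$, whose hopping decays as $|x-y|^{-1}$. Its correlations satisfy $|\omega(a_y^*a_0)|=1/(\pi|y|)$ for odd $y$.

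Suppose that a flow with generator bounded in $\mathcal F_a$, for some $a>0$, mapped $\omega$ to a gapped ground state of an almost local interaction. After conjugation, $\omega$ would have a gap $g$ for a dynamics $\sigma$ satisfying (3.6), whose generator $\delta$ preserves $\mathcal B$.

Choose a Gevrey function $\psi$ with $\psi=0$ below $g/2$ and $\psi=1$ above $g$, and define $h$ by $\widehat h(\xi)=\psi(\xi)/(i\xi)$. Then $h\in L^2$, and we can arrange that $|h(t)|\le Ce^{-|t|^{\theta'}}$ for $|t|\ge1$. The odd operator $B=\int h(t)\sigma_t(\delta a_0)\,dt$ satisfies $I_1(B)<\infty$, $B\Omega=a_0\Omega$, and $B^*\Omega=0$ in the GNS representation of $\omega$. Hence
$$\sum_y|\omega(a_y^*a_0)|=\sum_y|\omega(\{a_y^*,B\})|\le2I_1(B)<\infty,$$
which is a contradiction. The condition $\alpha>d$ therefore cannot be weakened to $\alpha\ge d$ in general.

## References

[AM] H. Araki and H. Moriya, *Equilibrium statistical mechanics of fermion lattice systems*, Rev. Math. Phys. **15**, 93–198 (2003).

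[BHM] S. Bravyi, M. B. Hastings, and S. Michalakis, *Topological quantum order: stability under local perturbations*, J. Math. Phys. **51**, 093512 (2010).

[BMNS] S. Bachmann, S. Michalakis, B. Nachtergaele, and R. Sims, *Automorphic equivalence within gapped phases of quantum lattice systems*, Commun. Math. Phys. **309**, 835–871 (2012).

[BP] J.-B. Bru and W. de Siqueira Pedra, *Lieb–Robinson Bounds for Multi-Commutators and Applications to Response Theory*, Springer (2017).

[CD] S. Chatterjee and P. S. Dey, *Multiple phase transitions in long-range first-passage percolation on square lattices*, Comm. Pure Appl. Math. **69**, 203–256 (2016).

[DMTL] G. De Palma, M. Marvian, D. Trevisan, and S. Lloyd, *The quantum Wasserstein distance of order 1*, IEEE Trans. Inf. Theory **67**, 6627–6643 (2021).

[FGCG] M. Foss-Feig, Z.-X. Gong, C. W. Clark, and A. V. Gorshkov, *Nearly linear light cones in long-range interacting quantum systems*, Phys. Rev. Lett. **114**, 157201 (2015).

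[GGC] Z. Gong, T. Guaita, and J. I. Cirac, *Long-range free fermions: Lieb–Robinson bound, clustering properties, and topological phases*, Phys. Rev. Lett. **130**, 070401 (2023), arXiv:2210.05389.

[HW] M. B. Hastings and X.-G. Wen, *Quasiadiabatic continuation of quantum states*, Phys. Rev. B **72**, 045141 (2005).

[Ki] A. Kitaev, *Anyons in an exactly solved model and beyond*, Ann. Phys. **321**, 2–111 (2006).

[KS] A. Kapustin and N. Sopenko, *Local Noether theorem for quantum lattice systems and topological invariants of gapped states*, J. Math. Phys. **63**, 091903 (2022).

[LD] L. Lepori and L. Dell'Anna, *Long-range topological insulators and weakened bulk-boundary correspondence*, arXiv:1612.08155.

[Li] K. Li, *Local observable errors from truncating interaction tails in gapped quantum lattice systems*, arXiv:2608.15576.

[LL] M. F. Lapa and M. Levin, *Stability of ground state degeneracy to long-range interactions*, arXiv:2107.11396.

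[MZ] S. Michalakis and J. P. Zwolak, *Stability of frustration-free Hamiltonians*, Commun. Math. Phys. **322**, 277–302 (2013).

[T1] S. Teufel, *Lossless propagation bounds for long-range fermionic interactions*, arXiv preprint (November 2026).

[T2] S. Teufel, *Bulk gap stability and spectral flow for fermions with weak long-range interactions*, arXiv:2610.40299.

[T3] S. Teufel, *Non-equilibrium almost-stationary states and linear response for gapped quantum systems*, Commun. Math. Phys. **373**, 621–653 (2020).

[TW] S. Teufel and T. Wessel, *Lieb–Robinson bounds, automorphic equivalence and LPPL for long-range interacting fermions*, Math. Phys. Anal. Geom. **29**, 56 (2026).

[YL] C. Yin and A. Lucas, *Prethermalization and the local robustness of gapped systems*, Phys. Rev. Lett. **131**, 050402 (2023).
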